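\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbf R}
\renewcommand{\P}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\Var}{\operatorname{\mathbf{Var}}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Conv}{\operatorname{Conv}}
\newcommand{\Kol}{\operatorname{Kol}}
\newcommand{\Was}{\operatorname{Was}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Gaussian polytopes in all dimensions]{A dimension-free central limit theorem for the vertices of Gaussian polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K_n$ be the convex hull of $n$ independent standard Gaussian points in $\R^d$. We prove that the number of vertices of $K_n$ is close to normal whenever its variance is large, with an error bound that depends on the variance alone. Thus, however $d$ varies with $n$, the central limit theorem holds exactly when the probability that the points are in convex position tends to zero. For faces of any fixed dimension at least three, a large variance is not enough.
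\end{abstract}

\maketitle

\section{The main result}

Let $X_1,\dots,X_n$ be independent points of $\R^d$ with the standard normal distribution $\Psi$, where $d\ge 2$ and $n\ge d+2$. The {\sl Gaussian polytope} is $K_n=\Conv(X_1,\dots,X_n)$, and $f_s(K_n)$ is the number of its $s$-dimensional faces. The points are {\sl in convex position} if $f_0(K_n)=n$.

For fixed $d$, the number of vertices is asymptotically normal as $n\to\infty$ \cite{BV}. Gaussian polytopes are also a basic model of high-dimensional geometry, where $d$ grows with $n$, and it is natural to ask for which sequences of pairs $(n,d)$ the central limit theorem survives. As far as we know, this question has been open in every regime where $\log n$ is comparable to $d$, or to a higher power of $d$.

An integer valued random variable can be close to normal only if its variance is large. Our main result says that this is the only obstruction.

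\begin{theorem}\label{th:main}
There are absolute constants $c,C>0$ such that for all $d\ge2$, all $n\ge d+2$ and all real $t$,
\[
\Big|\P\Big(\frac{f_0(K_n)-\E f_0(K_n)}{\sqrt{\Var f_0(K_n)}}\le t\Big)-\Phi(t)\Big|\le \frac{C}{(\Var f_0(K_n))^{c}} .
\]
\end{theorem}

\begin{corollary}\label{cor:iff}
Along an arbitrary sequence of pairs $(n,d)$, the following are equivalent.
\begin{itemize}
\item[(a)] The standardized number of vertices converges in distribution to the standard normal law.
\item[(b)] $\Var f_0(K_n)$ tends to infinity.
\item[(c)] The probability that $X_1,\dots,X_n$ are in convex position tends to zero.
\end{itemize}
\end{corollary}

The hardest case is when $n$ is exponential in $d$. Here the proof also gives the growth rate of the variance.

\begin{theorem}\label{th:var}
Assume that $d\to\infty$ and $(2\log n)/d\to\alpha\in(1/e,\infty)$. Let $\rho>1$ be the solution of $\rho(\rho-1)=\alpha(\rho+1)$. Then
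\[
(\Var f_0(K_n))^{2/d}\longrightarrow e\alpha\,\max\Big\{1,\ \frac{4\rho^2(\rho-1)}{(\rho+1)^3}\,e^{2/(\rho+1)}\Big\}.
\]
\end{theorem}

\begin{remark}
The second term in the maximum increases with $\alpha$, passes through $1$ at $\alpha\approx0.54$, and tends to $4$. It comes from sample points of unusually large norm, each of which hides exponentially many others.
\end{remark}

In fixed dimension all face numbers obey the central limit theorem. The uniform statement, however, does not extend to all of them.

\begin{theorem}\label{th:faces}
For every fixed $s\ge3$ there is $\alpha>0$ with the following property. If $n=\lceil e^{\alpha d/2}\rceil$ and $d\to\infty$, then $\Var f_s(K_n)\to\infty$, while $f_s(K_n)=\binom n{s+1}$ with probability tending to one.
\end{theorem}

{\bf Notation.} The letters $c,C,c_0,c_1,\dots$ denote positive absolute constants, and the constants implicit in $O$ and $\Theta$ are absolute unless $d$ or $s$ has been fixed. Asymptotic statements refer to a sequence of pairs $(n,d)$, and inequalities along such a sequence are claimed from some term on.

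We write $B(s)$ for the closed ball of radius $s$ about the origin, $\kappa_d=\Vol B(1)$, and $K^y=\Conv(K\cup\{y\})$. The point $X$ has distribution $\Psi$, whose density on the sphere of radius $s$ is $\psi(s)=(2\pi)^{-d/2}e^{-s^2/2}$. The standard normal distribution function is $\Phi$, and $\bar\Phi=1-\Phi$. For a random variable $Y$, the Kolmogorov and Wasserstein distances of $(Y-\E Y)/\sqrt{\Var Y}$ from the standard normal law are $\Kol(Y)$ and $\Was(Y)$. Throughout,
\[
W=n-f_0(K_n),\qquad a=\sqrt{2\log n},\qquad \alpha=\frac{a^2}d,\qquad M=(e\alpha)^{d/2}.
\]
So $W$ counts the {\sl hidden} points, those lying in the convex hull of the others.

\section{History}

The expected number of vertices of a Gaussian polygon was found by R\'enyi and Sulanke \cite{RS}. Its asymptotics in every fixed dimension follow from the work of Affentranger and Schneider \cite{AS} and of Baryshnikov and Vitale \cite{BaV}. Hug and Reitzner \cite{HR} showed that, for fixed $d$,
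\begin{equation}\label{eq:HR}
\Var f_0(K_n)=O\big((\log n)^{(d-1)/2}\big).
\end{equation}
After earlier work by Hueter \cite{Hu}, the central limit theorem was proved by B\'ar\'any and Vu \cite[Theorem 1.2 and Remark 1.3]{BV}. Their result gives, for fixed $d\ge 2$,
\begin{equation}\label{eq:BV}
\Kol(f_0(K_n))\le(\log n)^{-(d-1)/4+o(1)}.
\end{equation}
Later Calka and Yukich \cite{CY} found the asymptotics of the variance, and Grote and Th\"ale \cite{GT} obtained cumulant bounds. Pafis and Pandis \cite{PP} proved variance lower bounds for rotationally invariant log-concave laws. The constants in these results depend on the dimension.

For growing $d$, most of the literature concerns expectations and thresholds. B\'ar\'any and F\"uredi \cite{BF} studied convex position of random points in a ball. Donoho and Tanner \cite{DT} studied neighborliness of Gaussian polytopes. The expected number of facets is treated in \cite{BLR} and, for other measures, in \cite{BP}. Thresholds for the measure of the hull are given in \cite{Pi,BCGTT}, and exact formulas for absorption probabilities in \cite{KZ}. Limit laws in growing dimension have been obtained for volumes of random simplices \cite{GKT} and, by Kabluchko \cite{Ka}, for face numbers of random cones spanned by slightly more than $d$ vectors. These do not reach the exponential sample sizes at which hidden points first appear.

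We use \eqref{eq:HR} and \eqref{eq:BV} to handle bounded dimensions. We also use several known techniques. Localization by visibility outside a fixed inner body appears in \cite{Re2,BV}. The Efron--Stein inequality was applied to random polytopes by Reitzner \cite{Re1}. Our normal approximation is based on a theorem of Chatterjee \cite{Ch}, and we bound the variance from below by its first Hoeffding projection, as in \cite{LP}.

We end this section with some standard facts. By Stirling's formula,
\begin{equation}\label{eq:stirling}
c\,d^{-1/2}(e/d)^{d/2}\le\kappa_d(2\pi)^{-d/2}\le(e/d)^{d/2}.
\end{equation}
The density of $|X|^2/d$ at $\rho>0$ is
\begin{equation}\label{eq:chi}
\Theta(\sqrt d)\,\rho^{-1}(\rho e^{1-\rho})^{d/2}.
\end{equation}
Chernoff's bound says that its lower tail at $\rho\le1$, and its upper tail at $\rho\ge1$, are at most $(\rho e^{1-\rho})^{d/2}$. If $\gamma(\theta)$ is the normalized area of a spherical cap of angular radius $\theta$, then
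\begin{equation}\label{eq:cap}
\frac{1}{2d}\sin^{d-1}\theta\le\gamma(\theta)\le\sin^{d-1}\theta\qquad(0\le\theta\le\pi/2).
\end{equation}
Finally, let $T\subset\R^N$ be compact and convex, and let $\Gamma$ be a $d\times N$ standard Gaussian matrix with first row $\Gamma_1$. Then
\begin{equation}\label{eq:tsirelson}
\E\Vol(\Gamma T)\le\kappa_d\Big(\E\max_{t\in T}\langle\Gamma_1,t\rangle\Big)^d.
\end{equation}
This combines Tsirelson's formula $\E\Vol(\Gamma T)=d!\,\kappa_d(2\pi)^{-d/2}V_d(T)$ for the intrinsic volumes \cite{Ts}, used in dimensions $d$ and $1$, with the inequality $V_d\le V_1^d/d!$ of Chevet \cite{Che} and McMullen \cite{Mc}.

\section{Two local models}\label{sec:models}

In Sections \ref{sec:models}--\ref{sec:threshold} we assume, unless stated otherwise, that
\begin{equation}\label{eq:standing}
d\to\infty\qquad\text{and}\qquad\alpha\ge1/4.
\end{equation}
There is no upper bound on $\alpha$. Put
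\[
\ell=\log\log n,\qquad L=d\log(2+\alpha).
\]
We write $U\preceq U'$, or $U'\succeq U$, if $U\le e^{o(L)}U'$, uniformly in any point or polytope on which the two sides depend. One checks directly that
\[
0.8d\le L\le\min\{d\ell,\,7\log n\},\qquad \ell=o(L),\qquad e^{-L}\le M\le e^L.
\]
Hence fixed powers of $d$, $\alpha$ and $\log n$, and factors $e^{O(\sqrt{\ell d})}$, are all $\preceq1$.

Let $g(\rho)=\alpha+1-\rho+\log\rho$. By \eqref{eq:chi}, about $e^{dg(\rho)/2}$ sample points have squared norm near $\rho d$. Let $\rho_*$ be the zero of $g$ in $(1,\infty)$. For a constant $\eta\in(0,1)$, to be chosen later, define
\[
r^2=a^2-10\ell,\qquad r_1^2=a^2+\eta L,\qquad R^2=\rho_*d,\qquad A=B(r_1)\setminus B(r).
\]
Then $r/a\to1$. Since $\rho_*>\alpha+1$, we have $R^2-a^2=(1+\log\rho_*)d\ge L$, and so $R>r_1$. From \eqref{eq:stirling} and $d/a^2\le4$ we get
\begin{equation}\label{eq:ball}
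n\psi(a)\kappa_d(a^2+t)^{d/2}\le Me^{2t}\quad(t\ge0),\qquad n\psi(a)\kappa_dr^d\succeq M .
\end{equation}

For $y\in\R^d$ let $C_y$ be the set of unit vectors $v$ with $\langle v,y\rangle>r$. It is empty for $y\in B(r)$. Otherwise it is a cap of angular radius $\theta_y=\arccos(r/|y|)$. We call $x$ and $y$ {\sl neighbors}, and write $x\sim y$, if $C_x\cap C_y\ne\emptyset$.

\begin{claim}\label{cl:local}
If $\mathcal X$ is finite and $x\in\Conv(B(r)\cup\mathcal X)$, then $x$ lies in the convex hull of $B(r)$ and the neighbors of $x$ in $\mathcal X$.
\end{claim}

\begin{proof}
Otherwise some unit vector $v$ satisfies $\langle v,x\rangle>r$, and $\langle v,x\rangle>\langle v,y\rangle$ for every neighbor $y\in\mathcal X$. As $v\in C_x$, all other $y\in\mathcal X$ have $\langle v,y\rangle\le r$. So $v$ strictly separates $x$ from $B(r)\cup\mathcal X$, a contradiction.
\end{proof}

The first model is
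\[
Y_1=\#\big\{i:\ X_i\in B(r_1),\ X_i\in\Conv\big(B(r)\cup\{X_j: j\ne i,\ X_j\sim X_i\}\big)\big\}.
\]
The second model, $Y_2$, is defined in the same way, except that only neighbors $X_j$ in $B(R)$ are used.

\section{The plan of the proof}

We pass between $W$, $Y_1$ and $Y_2$ by means of the following observation.

\begin{lemma}\label{le:transfer}
Suppose that $\Var(Y-Y')\le\epsilon^2\Var Y$ with $\epsilon\le1/2$. Then
\[
\Var Y'\ge\tfrac14\Var Y\qquad\text{and}\qquad\Kol(Y)\le2\sqrt{\Was(Y')+2\epsilon}.
\]
\end{lemma}

\begin{proof}
Both assertions come from the triangle inequality in $L^2$. For the second, it shows that the standardized variables are at $L^2$ distance at most $2\epsilon$. Then apply the standard bound $\Kol\le2\sqrt{\Was}$.
\end{proof}

The tool for normal approximation is \cite[Theorem 2.2]{Ch}, in the following form. Let $X_1',\dots,X_n'$ be an independent copy of the sample. For $I\subset\{1,\dots,n\}$, let $\mathcal X^I$ be the sample with $X_i$ replaced by $X_i'$ for all $i\in I$. For a function $f$ of the sample and $j\notin I$, put $\Delta_j^I=f(\mathcal X^I)-f(\mathcal X^{I\cup\{j\}})$.

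\begin{theorem}[Chatterjee]\label{th:chatterjee}
Let $Y=f(X_1,\dots,X_n)$ have variance $\sigma^2\in(0,\infty)$, and set
\[
T=\frac12\sum_{j=1}^n\ \sum_{I\not\ni j}\frac{\Delta_j^{\emptyset}\Delta_j^I}{\binom n{|I|}(n-|I|)}.
\]
Then
\[
\Was(Y)\le\frac{\sqrt{\Var T}}{\sigma^2}+\frac1{2\sigma^3}\sum_{j=1}^n\E|\Delta_j^\emptyset|^3 .
\]
\end{theorem}

For each $j$, the weights in the inner sum add up to one.

The difficulty in high dimension is that $K_n$ does not lie between two nearby balls. For bounded $\alpha$, the ratio $R/r$ stays away from one, and the sample points have influences of exponentially different sizes. We can therefore afford to lose a factor $e^{o(d)}$, but not a factor $C^d$. The proof has six steps.

\begin{itemize}
\item {\bf Step 1.} (Sandwiching) We show in Section \ref{sec:sandwich} that $K_n$ contains $B(r)$, and that half of the area of {\it every} facet lies in a slightly larger ball.

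\item {\bf Step 2.} (Influence) In Section \ref{sec:influence} we use this to bound the effect of adding a point $y$ by an explicit function $k(y)$. The key fact is that $\E k(X)^2$ is carried by radii smaller than $R$, at which there are many sample points.

\item {\bf Step 3.} (Variance) Section \ref{sec:variance} gives a matching lower bound on $\Var W$.

\item {\bf Step 4.} (Comparison) In Section \ref{sec:compare} we estimate $W-Y_1$ and $Y_1-Y_2$.

\item {\bf Step 5.} (Normal approximation) In Section \ref{sec:clt} we apply Theorem \ref{th:chatterjee} to $Y_2$. This is effective when $\alpha$ stays above a constant larger than $1/e$.

\item {\bf Step 6.} (The threshold) For $\alpha$ near $1/e$ the variance can grow arbitrarily slowly. In Section \ref{sec:threshold} we treat this case by coupling $W$ with a binomial variable.
\end{itemize}

The steps are combined in Section \ref{sec:final}. Theorem \ref{th:faces} is proved in Section \ref{sec:faces}.

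\section{Sandwiching}\label{sec:sandwich}

The first lemma holds for all $n$ and $d$.

\begin{lemma}\label{le:absorb}
If $n'<n$ and $x\ne0$, then $\P(x\in K_{n'})\le(a/|x|)^d$.
\end{lemma}

\begin{proof}
The polytope $K=\Conv(K_{n'}\cup\{0\})$ is the Gaussian image of the simplex $\Conv(0,e_1,\dots,e_{n'})$. The expected maximum of at most $n$ centered normal variables of variance at most one is at most $a$. So \eqref{eq:tsirelson} gives $\E\Vol K\le\kappa_da^d$. On the other hand, $\P(x\in K)$ is a non-increasing function of $|x|$, whence $\kappa_d|x|^d\,\P(x\in K)\le\E\Vol K$.
\end{proof}

Polar coordinates and \eqref{eq:stirling} show that, for $b,s>0$,
\begin{equation}\label{eq:tail}
\E\big[(b/|X|)^d;\,|X|>s\big]\le\frac d{s^2}\Big(\frac{eb^2}d\Big)^{d/2}e^{-s^2/2}.
\end{equation}
Take $b=s=a$, and use Chernoff's bound for the points in $B(a)$. This gives, again without \eqref{eq:standing},
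\begin{equation}\label{eq:EW}
\E W\le(1+1/\alpha)M\qquad\text{if }\alpha\le1 .
\end{equation}
Let $W'$ be the number of hidden points outside $B(r_1)$. The choice $b=a$, $s=r_1$ gives
\begin{equation}\label{eq:EW'}
\E W'\le4Me^{-\eta L/2}.
\end{equation}

\begin{lemma}\label{le:inner}
If $n-3\le n'\le n$, then $\P(B(r)\not\subset K_{n'})\le e^{-(\log n)^3}$. This remains true with any positive constant in place of $1/4$ in \eqref{eq:standing}.
\end{lemma}

\begin{proof}
If $B(r)\not\subset K_{n'}$, then the hyperplane through some $d$ sample points bounds an open halfspace that meets $B(r)$ and contains no sample point. Its measure is at least $\bar\Phi(r)$, and $n\bar\Phi(r)\ge(\log n)^5/(4r)\ge(\log n)^4$. So the probability in question is at most $2n^d\exp(-\frac12(\log n)^4)$. Since $d/\log n$ is bounded, the lemma follows.
\end{proof}

Put $r_0^2=a^2+500\ell$. A polytope is {\sl regular} if it contains $B(r)$ and at least half of the area of each of its facets lies in $B(r_0)$.

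\begin{lemma}\label{le:regular}
If $n-3\le n'\le n$, then $K_{n'}$ is regular with probability at least $1-e^{-20L}$.
\end{lemma}

\begin{proof}
Let $F=\Conv(X_1,\dots,X_d)$, let $\bar X$ be its centroid, and let $h$ be the distance of its hyperplane from the origin. The average of $|z|^2-h^2$ over $z\in F$ is
\[
Q=\big(|\bar X|^2-h^2\big)+\frac1{d(d+1)}\sum_{i=1}^d|X_i-\bar X|^2 .
\]
The vectors $X_i-\bar X$ determine the normal direction of $F$ and are independent of $\bar X$. Hence $dh^2$, $d(|\bar X|^2-h^2)$ and $\sum|X_i-\bar X|^2$ are independent chi-square variables, with $1$, $d-1$ and $d(d-1)$ degrees of freedom. Thus $Q$ is independent of $h$, and
\[
\E e^{dQ/4}\le2^d,\qquad \P(h\ge s)\le e^{-ds^2/2}.
\]

Call a $d$-subset of the sample bad if $h^2>a^2+250\ell$, or if both $h\ge r$ and $Q>125\ell$. The expected number of bad subsets is at most
\[
e^{-125d\ell}+e^{5d\ell}\,2^de^{-125d\ell/4}\le e^{-25L}.
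\]
Suppose there are none, and that $B(r)\subset K_{n'}$. Then every facet has $h\ge r$, and so $h^2+2Q\le r_0^2$. By Markov's inequality, $|z|^2\le h^2+2Q$ on at least half of the facet. Lemma \ref{le:inner} finishes the proof.
\end{proof}

\section{The influence of one point}\label{sec:influence}

Let $w(y)=\sqrt{\max\{0,1-a^2/|y|^2\}}$. Define $k(y)=0$ on $B(r)$, and
\[
k(y)=\frac{|y|}r\max\big\{Mw(y)^d,\,3^{-d}\big\}\qquad\text{for }|y|>r.
\]
This is a non-decreasing function of $|y|$. Let $k_*$ be one plus its value at $|y|=R$.

\begin{claim}\label{cl:cap}
Let $|y|>r$ and $t\ge10\ell$, and let $\theta\in[0,\pi/2]$ satisfy $\sin\theta\le\sqrt t/a$. Then
\[
\frac{|y|}r\,M\gamma(\theta_y+\theta)\le a\,e^{10\sqrt{td}}\,k(y).
\]
\end{claim}

\begin{proof}
By \eqref{eq:cap}, $\gamma(\theta_y+\theta)\le(\sin\theta_y+\sin\theta)^{d-1}$. This holds for $\theta_y+\theta>\pi/2$ too, since the right side is then at least one. Also $\sin\theta_y\le w(y)+\sqrt{10\ell}/a$. Hence
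\[
M\gamma(\theta_y+\theta)\le aM\big(w(y)+2\sqrt t/a\big)^d=a\big(\sqrt{e\alpha}\,w(y)+2\sqrt{et/d}\big)^d.
\]
The last bracket is at most $\max\{\sqrt{e\alpha}\,w(y),1/3\}\,(1+10\sqrt{t/d})$.
\end{proof}

\begin{lemma}\label{le:influence}
For every regular polytope $K$ and every $y$,
\[
n\psi(a)\Vol(K^y\setminus K)\preceq k(y).
\]
\end{lemma}

\begin{proof}
We may assume that $|y|>r$. Up to a null set, $K^y\setminus K$ is the union of the pyramids with apex $y$ over the facets $F$ visible from $y$. Such a pyramid has height at most $|y|$, while the hyperplane of $F$ is at distance at least $r$ from the origin. By regularity, the volume of the pyramid is at most $2|y|/r$ times that of the cone $\Conv(\{0\}\cup(F\cap B(r_0)))$.

These cones lie in $B(r_0)$ and have disjoint interiors. The outer unit normal of a visible facet $F$ belongs to $C_y$, and it makes an angle at most $\theta=\arccos(r/r_0)$ with each point of $F\cap B(r_0)$. Therefore
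\[
\Vol(K^y\setminus K)\le\frac{2|y|}r\,\kappa_dr_0^d\,\gamma(\theta_y+\theta).
\]
Now apply \eqref{eq:ball}, and Claim \ref{cl:cap} with $t=510\ell$.
\end{proof}

Next we compute the moments of $k$. For $q=1,2$ and $\rho>\alpha$ set
\[
G_q(\rho)=g(\rho)+q\log(1-\alpha/\rho).
\]
This function is strictly concave, and its maximum point $\rho_q$ solves $(\rho-1)(\rho-\alpha)=q\alpha$. Thus $\rho_1=\alpha+1$ and $G_1(\rho_1)=0$. Also $\rho_2\in[\alpha+1,\alpha+2]$ solves the equation in Theorem \ref{th:var}. Define
\[
\beta=e\alpha\Big(1-\frac\alpha{\rho_2}\Big),\qquad S=M^2e^{dG_2(\rho_2)/2}=\beta^de^{dg(\rho_2)/2},\qquad V=M+S.
\]
The bounds on $\rho_2$, together with $G_2(\rho_2)\ge G_2(\rho_1)$ and $G_1(\rho_2)\le0$, give
\begin{equation}\label{eq:S}
\frac{e\alpha}{\alpha+1}\le\beta\le2e,\qquad
M\Big(\frac{e\alpha}{\alpha+1}\Big)^{d/2}\le S\le M\beta^{d/2}\le M^2e^{-d/18}.
\end{equation}
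Substituting $\alpha=\rho_2(\rho_2-1)/(\rho_2+1)$ we find
\begin{equation}\label{eq:key}
1-\frac\alpha{\rho_2}=\frac2{\rho_2+1},\qquad g(\rho_2)=\log\rho_2-\frac{\rho_2-1}{\rho_2+1}>0 .
\end{equation}
So $\rho_2<\rho_*$ for every $\alpha$. This is the key fact announced in Step 2.

\begin{lemma}\label{le:moments}
The following estimates hold.
\begin{itemize}
\item[(i)] $n\P(|X|>r)\preceq2^dM$, \ $n\E k(X)\preceq M$ \ and \ $n\E k(X)^2\preceq S$.
\item[(ii)] $n\E[k(X)^q;\,|X|>R]\preceq k_*^q$ for $q=1,2$.
\item[(iii)] $k_*^2\preceq1+e^{-c_0L}S$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $G_0=g$. For $q=0,1,2$ we have $G_q'\le-1/2$ on $[\alpha+6,\infty)$. Since $r^2\ge d/5$, formula \eqref{eq:chi} gives, for every $\rho'>0$,
\begin{equation}\label{eq:laplace}
n\E\big[(|X|/r)^2w(X)^{qd};\,|X|^2>\rho'd\big]\le C\sqrt d\,(\alpha+7)\sup_{\rho>\rho'}e^{dG_q(\rho)/2},
\end{equation}
where the supremum is taken within the domain of $G_q$.

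First take $\rho'=r^2/d$. For $q=0$ the supremum is at most $e^{5\ell}M$ if $r^2>d$, and it equals $n\le e^{5\ell+d/2}\le e^{5\ell}2^dM$ otherwise. This is the first bound in (i). It also shows that the term $3^{-d}$ in the definition of $k$ contributes $\preceq3^{-qd}2^dM$ to $n\E k(X)^q$. This is at most $M$ for $q=1$, and at most $S$ for $q=2$ by \eqref{eq:S}. By \eqref{eq:laplace}, the term $Mw^d$ contributes $\preceq M^qe^{dG_q(\rho_q)/2}$. This proves (i).

Next take $\rho'=\rho_*$. All three functions $G_q$ decrease beyond $\rho_*$, and $g(\rho_*)=0$. This proves (ii).

Finally, $k_*^2\preceq1+Se^{-dD(\alpha)/2}$, where $D(\alpha)=G_2(\rho_2)-G_2(\rho_*)$. The function $D$ is continuous, and positive because $\rho_2\ne\rho_*$. As $\alpha\to\infty$ we have $\rho_*-\alpha\sim\log\alpha$, so that
\[
G_2(\rho_2)=-\log\alpha+O(1),\qquad G_2(\rho_*)=-2\log\alpha+O(\log\log\alpha).
\]
Hence $D(\alpha)\ge2c_0\log(2+\alpha)$ on $[1/4,\infty)$ for some $c_0>0$, and (iii) follows.
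\end{proof}

The same function $k$ controls the number of neighbors. Set
\[
m(y)=n\Psi\{x\in A:\ x\sim y\},\qquad\Lambda=e^{15\sqrt\eta L}.
\]

\begin{lemma}\label{le:neighbors}
We have $n\Psi(A)\le Me^{3\eta L}$. Moreover, $m(y)\le\Lambda k(y)$ for all $y$, and $n\Psi\{y:\ y\sim x\}\le\Lambda$ for all $x\in A$.
\end{lemma}

\begin{proof}
By \eqref{eq:ball}, $n\Psi(A)\le n\psi(r)\kappa_dr_1^d\le Me^{5\ell+2\eta L}$. Let $\theta=\arccos(r/r_1)$. Claim \ref{cl:cap} with $t=\eta L+10\ell$ gives $M\gamma(\theta_y+\theta)\le e^{12\sqrt\eta L}k(y)$ for $|y|>r$. By rotational symmetry,
\[
m(y)\le n\Psi(A)\gamma(\theta_y+\theta),\qquad n\Psi\{y:\ y\sim x\}\le n\E[\gamma(\theta_X+\theta);\,|X|>r].
\]
It remains to use $n\E k(X)\preceq M$.
\end{proof}

\section{The variance}\label{sec:variance}

\begin{theorem}\label{th:lower}
$\Var W\succeq V$.
\end{theorem}

\begin{proof}
Let $u(y)$ be the expected increase in the number of hidden points when $y$ is added to $X_1,\dots,X_{n-1}$, that is,
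\[
u(y)=\P(y\in K_{n-1})+(n-1)\,\E\Psi(K_{n-2}^y\setminus K_{n-2}).
\]
By Carath\'eodory's theorem, a hidden point stays hidden after the removal of one other point, with at most $d+1$ exceptions. By symmetry, $\E u(X)\le(d+2)\E W/n$. The variables $\E(W|X_i)-\E W$ are mutually orthogonal projections of $W$, so $\Var W\ge n\Var u(X)$. Consequently,
\begin{equation}\label{eq:hajek}
\Var W\ge\tfrac12\lambda^2\,n\P(u(X)\ge\lambda)\qquad\text{whenever }\lambda\ge4(d+2)\E W/n.
\end{equation}
We use this twice.

{\it Inner points.} Suppose that $\alpha\le3/5$. By \eqref{eq:EW}, $\E W/n\le5(\alpha e^{1-\alpha})^{d/2}$ is exponentially small in $d$. By Lemma \ref{le:inner}, $u\ge1/2$ on $B(r)$. So \eqref{eq:hajek} with $\lambda=1/2$, and \eqref{eq:ball}, give $\Var W\succeq M$.

{\it Outer points.} Suppose that $\beta$ converges to a limit larger than one. We show that $\Var W\succeq S$. Define $b$ by $n\bar\Phi(b)=1/4$. Then $r^2<b^2<a^2-1$ and $ne^{-b^2/2}\ge b/2$. The annulus $A_0=\{x:\ b^2\le|x|^2\le b^2+1\}$ has volume at least $\frac d2\kappa_db^{d-2}$, so by \eqref{eq:stirling},
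\[
n\Psi(A_0)\ge c\,(eb^2/d)^{(d-1)/2}.
\]

Let $\theta=\arccos(r/a)$ and $\theta'=\arccos\sqrt{\alpha/\rho_2}$. Take $y$ with $\theta_y\ge\theta+\theta'$, and take $x\in A_0$ at an angle at most $\theta'$ from $y$. Then $C_x\subset C_y$. The set $B(r)^y$ is the intersection of the halfspaces $\langle v,\cdot\rangle\le r$ over the unit vectors $v\notin C_y$, so it contains $x$. On the other hand, if $x\in K_{n-2}$ then some sample point has $\langle X_i,x\rangle\ge|x|^2$, and this has probability at most $1/4$. By Lemma \ref{le:inner}, $x$ lies in $K_{n-2}^y\setminus K_{n-2}$ with probability at least $1/2$. Using \eqref{eq:cap}, we obtain
\[
u(y)\ge\frac{n-1}2\,\Psi(A_0)\gamma(\theta')\ge\lambda:=\frac cd\Big(\frac{\beta b^2}{a^2}\Big)^{(d-1)/2}=\beta^{d/2}e^{o(d)}.
\]
This $\lambda$ is exponentially large, so it is admissible in \eqref{eq:hajek}.

Let $\epsilon=\tan\theta\tan\theta'=O(\sqrt{\ell d}/a^2)$, which tends to zero. The condition $\theta_y\ge\theta+\theta'$ reads
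\[
|y|^2\ge\rho_2d\,(1-\epsilon)^{-2}=\rho_2d+O(\sqrt{\ell d}).
\]
By \eqref{eq:chi} and $g'\ge-1$, we get $n\P(u(X)\ge\lambda)\succeq e^{dg(\rho_2)/2}$. Hence $\Var W\succeq S$.

To finish, it is enough to treat sequences along which $\beta$ converges and $\alpha$ stays on one side of $3/5$. If $\alpha\ge3/5$, then \eqref{eq:S} gives $\beta\ge3e/8>1$ and $S\ge M$, and the outer points suffice. If $\alpha\le3/5$, then $\Var W\succeq M$. In that case either $\lim\beta>1$, so that $\Var W\succeq S$ as well, or $S\preceq M$ by \eqref{eq:S}.
\end{proof}

\section{Comparing the models}\label{sec:compare}

Suppose that every $n-1$ of the sample points contain $B(r)$ in their convex hull. Then $W=Y_1+W'$ by Claim \ref{cl:local}. So Lemma \ref{le:inner} gives
\begin{equation}\label{eq:decomp}
\E(W-Y_1-W')^2\le n^3e^{-(\log n)^3}\le e^{-10L}.
\end{equation}

\begin{lemma}\label{le:far}
$\Var W'\preceq e^{-\eta L/2}V$.
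\end{lemma}

\begin{proof}
When $X_n$ is added to the other points, $W'$ increases by $J_0+J$. Here $J_0$ indicates that $X_n$ is hidden and outside $B(r_1)$. The variable $J$ counts the vertices of $K_{n-1}$ outside $B(r_1)$ that are not vertices of $K_n$. By the Efron--Stein inequality,
\[
\Var W'\le2\E W'+2n\E J^2.
\]
The first term is covered by \eqref{eq:EW'}.

Suppose that $q$ specified points are counted by $J$, and let $K$ be the hull of the remaining $n-1-q$ points among $X_1,\dots,X_{n-1}$. Then $K_n=K^{X_n}$, and all $q$ points lie in the set $D_q=K^{X_n}\setminus(K\cup B(r_1))$, which is independent of them. Writing $J^2=J+J(J-1)$, we get
\[
n\E J^2\le\sum_{q=1}^2n\,\E\big(n\Psi(D_q)\big)^q .
\]
We split each expectation into three parts.

If $K$ is regular, then $n\Psi(D_q)\preceq e^{-\eta L/2}k(X_n)$ by Lemma \ref{le:influence}, because $\psi(r_1)=e^{-\eta L/2}\psi(a)$. By Lemma \ref{le:moments}(i), this part is $\preceq e^{-\eta L/2}V$.

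If $K$ contains $B(r)$ but is not regular, then $D_q$ is empty unless $|X_n|>r$. This part is at most $e^{-20L}(n\P(|X|>r))^{q+1}\le e^{-10L}$, by Lemmas \ref{le:regular} and \ref{le:moments}(i).

The part where $K$ does not contain $B(r)$ is at most $n^3e^{-(\log n)^3}\le e^{-10L}$. Since $V\ge e^{-L}$, the lemma follows.
\end{proof}

\begin{lemma}\label{le:truncate}
$\E(Y_1-Y_2)^2\preceq\Lambda^2k_*^2$.
\end{lemma}

\begin{proof}
We have $0\le Y_1-Y_2\le U$, where $U$ is the number of pairs of sample points $x\sim y$ with $x\in A$ and $|y|>R$. Put $\mu_q=n\E[m(X)^q;\,|X|>R]$. Two such pairs are disjoint, or share only $y$, or share only $x$, or coincide. By Lemma \ref{le:neighbors}, these four cases give
\[
\E U^2\le\mu_1^2+\mu_2+\Lambda\mu_1+\mu_1 .
\]
Finally, $\mu_q\preceq(\Lambda k_*)^q$ by Lemmas \ref{le:neighbors} and \ref{le:moments}(ii).
\end{proof}

\section{Central limit theorem for the second model}\label{sec:clt}

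\begin{theorem}\label{th:local}
Assume that $\alpha\ge1/e$. Then $\Var Y_2\preceq\Lambda^2V$. If, in addition, $\Var Y_2\succeq V$, then
\[
\Was(Y_2)\preceq\Lambda^3k_*/\sqrt V.
\]
\end{theorem}

\begin{proof}
Let the pool $\mathcal P$ consist of the points $X_i$ and $X_i'$, together with one more independent Gaussian point $y'$. For $x\in A$ let $N(x)=\{y\in B(R):\ y\sim x\}$, so that $x\in N(x)$. For every $n$-subset $\mathcal X$ of the pool,
\[
Y_2(\mathcal X)=|\mathcal X\cap B(r)|+\sum_{x\in\mathcal P\cap A}\xi_x(\mathcal X),
\]
where $\xi_x\in\{0,1\}$ depends only on $\mathcal X\cap N(x)$.

Let $\chi$ be the indicator of $B(r)$ if $r^2\le d$, and of its complement otherwise. Chernoff's bound gives $n\E\chi(X)\le e^{5\ell}M$. For $y\in\mathcal P$ put
\[
Z(y)=\chi(y)+\#\{x\in\mathcal P\cap A:\ y\in N(x)\}.
\]
Exchanging a point $y$ of $\mathcal X$ for another pool point $z$ changes $Y_2$ by at most $Z(y)+Z(z)$. Given $y$, the points $x\ne y$ contribute to $Z(y)$ a binomial variable with mean at most $2m(y)$. By Lemmas \ref{le:moments} and \ref{le:neighbors},
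\begin{equation}\label{eq:Z}
n\E Z(X_1)^2\le Cn\big(\E\chi(X)+\Psi(A)+\E m(X)+\E m(X)^2\big)\preceq\Lambda^2V.
\end{equation}
The first assertion now follows from the Efron--Stein inequality.

Let $Z^*=\max_{y\in\mathcal P}Z(y)$, and let $N^*$ be one plus the largest value of $|\mathcal P\cap N(x)|$ over $x\in\mathcal P\cap A$. Note that $Z(y)\le1$ for $|y|>R$. A binomial variable with mean $\mu$ exceeds $t\ge6\mu$ with probability at most $2^{-t}$. So Lemma \ref{le:neighbors} and the union bound show that
\begin{equation}\label{eq:max}
Z^*\le C\Lambda k_*\log n,\qquad N^*\le C\Lambda\log n
\end{equation}
outside an event of probability $n^{-20}$. Both quantities are always at most $3n$, and $V\ge1$, so that event is negligible in what follows. In particular,
\begin{equation}\label{eq:third}
\sum_j\E|\Delta_j^\emptyset|^3\preceq\Lambda^3k_*V.
\end{equation}

It remains to bound $\Var T$. Replace one of the $2n$ variables, say $y\in\{X_i,X_i'\}$, by $y'$. Then $\Delta_i^I$ changes by at most $Z(y)+Z(y')$. For $j\ne i$, the change in $\Delta_j^I$ is a second difference of $Y_2$. The term $|\mathcal X\cap B(r)|$ cancels in it. So does $\xi_x$, unless $N(x)$ meets both $\{y,y'\}$ and $\{X_j,X_j'\}$, and in that case $\xi_x$ contributes at most $2$.

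These bounds do not depend on $I$, and their sum over all $j$ is at most $2N^*(Z(y)+Z(y'))$. Since every $|\Delta_j^I|$ is at most $2Z^*$, the variable $T$ changes by at most $4Z^*N^*(Z(y)+Z(y'))$. The Efron--Stein inequality, \eqref{eq:Z} and \eqref{eq:max} yield
\[
\Var T\le Cn\,\E\big(Z^*N^*Z(X_1)\big)^2\preceq\Lambda^6k_*^2V.
\]
Insert this and \eqref{eq:third} into Theorem \ref{th:chatterjee}.
\end{proof}

\section{A coupling near the threshold}\label{sec:threshold}

\begin{lemma}\label{le:binomial}
There is an absolute constant $\delta>0$ such that the following holds. If $1/4\le\alpha\le1/e+\delta$, then $W$ can be coupled with a binomial variable $Y^*$, with parameters $n$ and $p=o(1)$, so that $\E(W-Y^*)^2\le e^{-cd}$.
\end{lemma}

\begin{proof}
Take $\eta=10^{-8}$ and $\delta=\eta/100$. Now $0.8d\le L\le d$ and $M\le e^{2\delta d}$. By \eqref{eq:S} and Lemma \ref{le:moments},
\[
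n\E k(X)^2\le e^{-d/20},\qquad V\le2e^{2\delta d}.
\]
So \eqref{eq:EW'}, \eqref{eq:decomp} and Lemma \ref{le:far} give $\E(W-Y_1)^2\le e^{-\eta d/4}$, and it suffices to treat $Y_1$.

Let $\nu$ be the number of sample points in $B(r_1)$. By Chernoff's bound and Lemma \ref{le:neighbors}, $\E\nu\le M+n\Psi(A)\le\Lambda$. For $x\in A$ let $N'(x)$ be the set of its neighbors outside $B(r_1)$. Give each sample point $x\in A$ its own Poisson process $\Pi_x$ on $N'(x)$ with intensity $n\Psi$, independently for different points. Let $Y^*$ count the sample points in $B(r)$, together with those $x\in A$ that lie in $\Conv(B(r)\cup\Pi_x)$. Then $Y^*$ is binomial, with $p\le\Lambda/n$.

We couple $Y_1$ with $Y^*$ conditionally on the sample points in $B(r_1)$. The coupling can fail in three ways.

First, two sample points in $A$ may be neighbors. By the Cauchy--Schwarz inequality, the probability of this is at most
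\[
n\E[m(X);\,X\in A]\le\Lambda\sqrt{n\Psi(A)\cdot n\E k(X)^2}\le\Lambda^2e^{-d/40}.
\]

Second, let $N'$ be the union of the sets $N'(x)$ over the sample points $x\in A$, so that $\Psi(N')\le\nu\Lambda/n$. We replace the sample inside $N'$ by a Poisson process $\Pi$ with intensity $n\Psi$. Only the numbers of points have to be coupled. The original number is binomial with parameters $n-\nu$ and $p'=\Psi(N')/\P(|X|>r_1)\le2\nu\Lambda/n$. Its total variation distance from the Poisson law with the same mean is at most $p'$, see \cite{BHJ}. That mean differs from $n\Psi(N')$ by $|\nu-\E\nu|p'$. So this replacement fails with probability at most
\[
\E\big[p'(1+\nu+\Lambda)\big]\le C\Lambda^3/n\le C\Lambda^3e^{-d/8}.
\]

Third, we obtain $\Pi_x$ from $\Pi\cap N'(x)$ by resampling the part of $N'(x)$ that is shared with some other $N'(x')$, independently for each $x$. The resulting processes are independent. Nothing changes unless an old or a new point falls in a shared part. The probability of that is at most
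\[
2\,\E\sum_{x\ne x'}n\Psi\big(N'(x)\cap N'(x')\big)\le2n\E m(X)^2\le2\Lambda^2e^{-d/20}.
\]

If none of the three failures occurs, then $Y_1=Y^*$. Both variables lie between $0$ and $\nu$, and $\E\nu^4\le C\Lambda^4$. By the Cauchy--Schwarz inequality, $\E(Y_1-Y^*)^2\le C\Lambda^4e^{-d/80}$. Since $\Lambda^4\le e^{0.006d}$, this is exponentially small.
\end{proof}

\section{Proofs of Theorems \ref{th:main} and \ref{th:var}}\label{sec:final}

\begin{proof}[Proof of Theorem \ref{th:var}]
Assume that $d\to\infty$ and $\alpha\ge1/e$. Then $V\ge1$, so $k_*^2\preceq V$ by Lemma \ref{le:moments}(iii). Section \ref{sec:compare} and Theorem \ref{th:local} give $\Var W\preceq\Lambda^2V$ for every fixed $\eta$. Letting $\eta$ tend to zero, and using Theorem \ref{th:lower}, we conclude that
\begin{equation}\label{eq:variance}
\Var W=Ve^{o(L)}.
\end{equation}
If $\alpha$ is bounded, then $L=O(d)$. Finally, \eqref{eq:key} shows that
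\[
(S/M)^{2/d}=\frac{4\rho_2^2(\rho_2-1)}{(\rho_2+1)^3}\,e^{2/(\rho_2+1)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
It is enough to find an absolute $c>0$ such that $\Kol(W)(\Var W)^c$ cannot tend to infinity along a sequence of pairs $(n,d)$. Along such a sequence $\Var W\to\infty$. After passing to a subsequence, we are in one of four cases.

{\it Case 1: $d$ is constant.} By \eqref{eq:HR} and \eqref{eq:BV}, the product is bounded for every $c<1/2$.

{\it Case 2: $d\to\infty$ and $\alpha\le1/4$.} By \eqref{eq:EW},
\[
\E W^2\le n\E W\le(d+1)(e^{5/4}/4)^{d/2}\to0,
\]
so this case does not occur.

{\it Case 3: $d\to\infty$ and $1/4\le\alpha\le1/e+\delta$.} A binomial variable $Y^*$ satisfies $\Was(Y^*)\le C/\sqrt{\Var Y^*}$. Lemmas \ref{le:binomial} and \ref{le:transfer} give $\Kol(W)\le C(\Var W)^{-1/4}$.

{\it Case 4: $d\to\infty$ and $\alpha\ge1/e+\delta$.} Here $(\log M)/L$ is bounded below by a positive absolute constant. So Lemma \ref{le:moments}(iii) gives $k_*^2\preceq e^{-c_1L}V$ with an absolute $c_1>0$. Choose $\eta$ so that $\Lambda^3\le e^{c_1L/4}$. By Section \ref{sec:compare} and Theorem \ref{th:lower},
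\[
\Var(W-Y_2)\preceq\big(e^{-\eta L/2}+e^{-c_1L/2}\big)\Var W .
\]
In particular $\Var Y_2\succeq V$, and Theorem \ref{th:local} gives $\Was(Y_2)\preceq e^{-c_1L/4}$. By Lemma \ref{le:transfer}, $\Kol(W)\le e^{-c_2L}$ with an absolute $c_2>0$. On the other hand, $\Var W\le e^{3L}$ by \eqref{eq:S} and \eqref{eq:variance}.

Thus $c=\min\{1/4,c_2/3\}$ works in every case.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:iff}]
Theorem \ref{th:main} shows that (b) implies (a). As the normal law has no atoms, (a) implies (c).

Assume (c), that is, $\P(W=0)\to0$. It suffices to prove (b) along subsequences of the four kinds above. In Case 1, $n$ must tend to infinity. Then \eqref{eq:BV} forces (b), because an integer valued variable with bounded variance has an atom of size bounded away from zero. Case 2 contradicts (c). In Case 3, Lemma \ref{le:binomial} gives $(1-p)^n\to0$, so $\Var Y^*\to\infty$ and hence $\Var W\to\infty$. In Case 4, apply \eqref{eq:variance}.
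\end{proof}

\section{Proof of Theorem \ref{th:faces}}\label{sec:faces}

Put $j=s+1$, and let $U=\binom nj-f_s(K_n)$ be the number of $j$-subsets that do not span a face. In this section $\alpha$ is a constant slightly smaller than $1/(ej)$, and $n=\lceil e^{\alpha d/2}\rceil$. We show that $\E U\to0$ and $\E U^2\to\infty$.

If $j$ sample points do not span a face, then their affine hull meets the convex hull of the other points. Project along this affine hull onto a space of dimension $d'=d-s$. The $j$ points go to a single Gaussian point with covariance $1/j$ times the identity, and the others go to independent standard Gaussian points. We apply Lemma \ref{le:absorb} in dimension $d'$, then \eqref{eq:tail} with both radii equal to $a\sqrt j$, and Chernoff's bound. This gives
\[
\E U\le\Big(1+\frac{d'}{ja^2}\Big)\Big(\frac{eja^2}{d'}\Big)^{d'/2}\to0 .
\]

For the second moment, let $\bar X$ be the centroid of $X_1,\dots,X_s$, and put
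\[
Z_i=\Big(1-\frac1{2j}\Big)\bar X+\frac1{2j}X_{s+i}\qquad(i=1,2).
\]
If $B(r)\subset K_n$ and $|Z_i|<r$, then $X_1,\dots,X_s,X_{s+i}$ do not span a face. The vectors $Z_\pm=(Z_1\pm Z_2)/2$ are independent and Gaussian, with coordinate variances
\[
v_+=\frac1j\Big(1+\frac1{8j}+\frac1{4j(j-1)}\Big),\qquad v_-=\frac1{8j^2}.
\]
Let $x=(\alpha-v_-)/v_+\in(0,1)$, and fix $0<x'<x$. Conditionally on $|Z_+|^2\le x'v_+d$, both $|Z_1|$ and $|Z_2|$ are less than $r$ with probability tending to one. Use \eqref{eq:chi} and Lemma \ref{le:inner}, sum over the $\Theta(n^{j+1})$ choices of indices, and let $x'$ tend to $x$. We obtain
\[
\E U^2\ge e^{dH(\alpha)/2-o(d)},\qquad H(\alpha)=(j+1)\alpha+1-x+\log x .
\]

By continuity, it remains to check that $H(1/(ej))>0$. At this value of $\alpha$ write $ex=1-z$. Then
\[
H=\log(1-z)+\frac{z+1/j}e,\qquad z=\frac1{jv_+}\Big(\frac{e+1}{8j}+\frac1{4j(j-1)}\Big).
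\]
For $j\ge5$ we have $z\le0.528/j\le0.106$. Hence $\log(1-z)\ge-1.06z$, and
\[
jH\ge\frac1e-0.528\Big(1.06-\frac1e\Big)>0.
\]
For $j=4$, direct evaluation gives $z=0.13024\dots$ and $H>0.0003$. \qed

\section{Concluding remarks}

{\it The rate.} Since $f_0(K_n)$ is integer valued, the exponent $c$ in Theorem \ref{th:main} cannot exceed $1/2$. Our proof gives a very small value, and we do not know the best one.

{\it Other faces.} Theorems \ref{th:main} and \ref{th:faces} do not decide whether a large variance implies normality for $f_1$ and $f_2$. Nor do they determine, for a given $s\ge1$, the full set of pairs $(n,d)$ for which $f_s(K_n)$ is close to normal.

\end{document}
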